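# The homomorphism threshold of odd cycles is exponentially small

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for an absolute constant $c>0$ and all large odd $\ell$, every $n$-vertex $C_\ell$-free graph of minimum degree at least $e^{-c\ell}n$ is $(\ell-1)$-colourable. Hence the homomorphism threshold of $C_\ell$ is at most $e^{-c\ell}$. The best previous upper bound was $(1-o(1))/\ell$. We also determine the order of the chromatic profile of $\{C_3,C_5,\dots,C_\ell\}$ for every fixed number of colours, answering a question of Böttcher, Frankl, Mergoni Cecchelli, Parczyk and Skokan.

## 1. Introduction

The *homomorphism threshold* $\delta_{\hom}(H)$ is the infimum of those $\alpha$ for which all $H$-free graphs $G$ with $\delta(G)\ge\alpha|G|$ are homomorphic to one finite $H$-free graph. The *chromatic profile* $\delta_\chi(\mathcal F,r)$ is the infimum of those $\alpha$ for which all $\mathcal F$-free graphs $G$ with $\delta(G)\ge\alpha|G|$ are $r$-colourable. Throughout, $\ell\ge5$ is odd.

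Determining $\delta_{\hom}(C_\ell)$ is a central open problem on these thresholds [7, Problem 2.9]. Thomassen [19] showed that $C_\ell$-free graphs of linear minimum degree have bounded chromatic number. Letzter and Snyder [11] for $\ell=5$, and Ebsen and Schacht [5] in general, proved $\delta_{\hom}(C_\ell)\le1/\ell$. Sankar [17] proved that the threshold is positive. The best general bounds are those of Wang, Wang and Xu [20]:
$$\ell^{-(2+o(1))\ell}\le\delta_{\hom}(C_\ell)\le\frac{2(\ell-1)}{2\ell(\ell-1)+1}=\frac{1-o(1)}{\ell}.$$
These leave open whether the decay is polynomial. We show that it is at least exponential.

**Theorem 1.** There are $c>0$ and $\ell_0$ such that, for odd $\ell\ge\ell_0$, every $C_\ell$-free graph $G$ with $\delta(G)\ge e^{-c\ell}|G|$ is $(\ell-1)$-colourable.

There is no assumption on $|G|$, and $K_{\ell-1}$ shows that the number of colours is optimal. As $K_{\ell-1}$ is $C_\ell$-free, Theorem 1 gives the upper bound in the next result.

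**Theorem 2.** For large odd $\ell$,
$$\ell^{-(1+o(1))\ell}\le\delta_{\hom}(C_\ell)\le e^{-c\ell}.$$
In particular, $\log(1/\delta_{\hom}(C_\ell))=\ell^{1+o(1)}$.

We do not determine the exact threshold. A factor $\log\ell$ remains in the exponent, and we obtain nothing new for short cycles such as $C_5$.

Let $\mathcal C_\ell=\{C_3,C_5,\dots,C_\ell\}$. Böttcher, Frankl, Mergoni Cecchelli, Parczyk and Skokan [3] showed that $\delta_\chi(\mathcal C_\ell,3)$ lies between $\Omega(\ell^{-2})$ and $O(\ell^{-1})$, and asked which order is correct. We answer this for every number of colours.

**Theorem 3.** For each fixed $q\ge1$, we have $\delta_\chi(\mathcal C_\ell,q+1)=\Theta_q(\ell^{-q})$.

The upper bound is the new part; a lower bound of this order appears in [20].

**Method.** Here, as in Illingworth [8], local colourability and large minimum degree together force global colourability. He works with neighbourhoods, and we work with balls of radius linear in $\ell$. His *dense pairs* are pairs whose common neighbourhood prevents them from being adjacent. Lemma 4 supplies something similar: pairs that cannot be joined by any short odd path.

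As in [20], we separate the edges lying on short odd cycles from the rest. The rest form a graph with bipartite balls. We dispose of it by giving the vertices random lists, using the clustering of [12, 14]. We then cut the remaining graph into highly connected pieces with small boundary and colour these from the lists. This step borrows breadth-first search arguments from [6], the use of small dense subgraphs to adjust cycle lengths from [9], and the colouring of near-cliques by matchings from [1].

## 2. Tools

Lengths count edges. We use the following classical results, where $F$ is a graph on $f\ge3$ vertices.

* (Mader [13]) Average degree at least $4k$ forces a $k$-connected subgraph.
* (Bondy [2]) If $\delta(F)>f/2$, then $F$ has cycles of all lengths from $3$ to $f$.
* (Pósa [16]) If $\delta(F)\ge(f+j)/2$, then any $j$ disjoint edges lie on a common Hamilton cycle.
* (Dirac) If $F$ is connected, it has a path on $\min(f,2\delta(F)+1)$ vertices.

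Also, average degree at least $4d$ forces a bipartite subgraph of minimum degree at least $d$.

**Lemma 4.** Let $t\ge2$ be an integer and let $\delta(J)\ge\alpha|J|$, where $\alpha>0$. Every $A\subseteq V(J)$ with $|A|\ge100t/\alpha^2$ contains distinct $x,y$ with the following property. For every set $Z$ of at most $t$ vertices and every even $j\in[2,t]$, there is an $x$–$y$ path of length $j$ whose interior avoids $Z$.

*Proof.* Put $q=\lceil2/\alpha\rceil\le3/\alpha$. Let $R$ be the graph on $A$ joining the pairs with at least $3t$ common neighbours in $J$. An independent $q$-set in $R$ would give $|J|\ge2|J|-3t\binom q2$, contradicting $|J|\ge100t/\alpha^2$. So any $a$ vertices of $R$ induce a graph of chromatic number at least $a/q$, which has a subgraph of minimum degree at least $a/q-1$.

Applying this twice gives a vertex $x$ whose $R$-neighbourhood contains a subgraph $R'$ of minimum degree at least $|A|/q^2-2\ge2t$. Take any $y\in V(R')$. Given $Z$ and $j$, greedily choose a path of length $j/2-1$ in $R'$ starting at $y$ and otherwise avoiding $Z$, and append $x$. Replace each edge by a path through an unused common neighbour outside $Z$. ∎

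**Lemma 5.** Let $J$ be bipartite with $\delta(J)\ge d\ge12$, let $h\ge\log_2|J|$, and let $x\in V(J)$. There are a subgraph $J'$ with $\delta(J')\ge d/6$, a side $A$ of a bipartition of $J'$, an integer $1\le i\le h$, and a set $K\ni x$ disjoint from $V(J')$, such that:

* every vertex of $K$ is within distance $h$ of $x$ in $J[K]$;
* every vertex of $A$ is joined to $x$ by a path of length exactly $i$ whose other vertices lie in $K$.

*Proof.* Let $\Lambda_0,\Lambda_1,\dots$ be the distance layers from $x$. Take the least $j\ge1$ with $|\Lambda_{j+1}|\le2|\Lambda_j|$. Then $j\le h$ and $|\Lambda_{j-1}|\le|\Lambda_j|$. For some $i\in\{j-1,j\}$, the set $\Lambda_i\cup\Lambda_{i+1}$ spans at least $d|\Lambda_j|/2$ edges on at most $3|\Lambda_j|$ vertices. It therefore contains a subgraph $J'$ of minimum degree at least $d/6\ge2$, so $i\ne0$. Take $A=V(J')\cap\Lambda_i$ and $K=\Lambda_0\cup\dots\cup\Lambda_{i-1}$. ∎

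**Corollary 6.** For an integer $t\ge1$, a graph with at most $2^h$ vertices and average degree at least $48t$ has a cycle of length between $2t$ and $2t+2h$.

*Proof.* Apply Lemma 5 to a bipartite subgraph with $d=12t$. Take a path of length $2t$ in $J'$ starting in $A$, and join its ends through $K$. ∎

## 3. The locally bipartite part

In Sections 3–6, $G$ is an $n$-vertex $C_\ell$-free graph with $\delta(G)\ge\alpha n$, where $\alpha=e^{-c\ell}$. Put
$$m=\ell-1,\qquad g=\gamma\ell,\qquad N=e^{5c\ell},\qquad h=\log_2(2N).$$
All other constants, including those in $O(\cdot)$ and $\Omega(\cdot)$, are absolute and do not depend on $\gamma$ or $c$. We choose $\gamma$ small compared with them, then $c$ small compared with $\gamma$, and finally $\ell$ large. Thus every $O(h)$ quantity below is less than $g$, and every $O(g)$ quantity is less than every $\Omega(\ell)$ quantity.

A cycle is *short* if its length is at most $g$. Let $G_1$ be the union of the short odd cycles of $G$. Let $G_0$ be the spanning subgraph formed by all other edges.

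**Lemma 7.** We have $|G_1|\le N$. Moreover, there is a set $T$ with $|T|\le N$ such that every vertex is within distance $2$ of $T$ in $G_0$.

*Proof.* For each $v\in V(G_1)$ fix a short odd cycle $C(v)$ through $v$, and a neighbour $v^+$ of $v$ on it. Some vertex $w$ is adjacent to $v^+$ for at least $\alpha|G_1|$ vertices $v$. Let $A$ be the set of these $v$, omitting $w$.

Any distinct $u,v\in A$ are joined by an odd path of length at most $g+3$. This is clear if $v^+=u$. Otherwise the walk $v\,v^+w\,u^+$ avoids $u$ and ends on $C(u)$. It contains a path from $v$ that meets $C(u)$ only at its last vertex. Continue to $u$ along the arc of the appropriate parity.

Since $G$ is $C_\ell$-free, Lemma 4 with $t=\ell$ gives $|A|<100\ell/\alpha^2$. Hence $|G_1|\le101\ell/\alpha^3\le\alpha N/2$.

If $n\le N$, take $T=V(G)$. Otherwise $\delta(G_0)\ge\alpha n/2$, and we take a maximal set $T$ of vertices with pairwise disjoint $G_0$-neighbourhoods. Then $|T|\le2/\alpha$. ∎

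**Lemma 8.** There is a random independent set $I$ of $G_0$ such that:

1. $\Pr(v\in I)\ge1/4$ for every vertex $v$;
2. for vertices at pairwise $G_0$-distance more than $g/2$, the events $\{v\in I\}$ are mutually independent;
3. there are at most $2N$ distinct events $\{v\in I\}$.

*Proof.* Let $d$ denote distance in $G_0$, and put $r=g/5$. For each vertex $v$ fix $\tau(v)\in T$ with $d(v,\tau(v))\le2$. For each $z\in T$ choose, all independently, a uniform bit $\sigma_z$ and an exponential variable $E_z$ of mean $20$.

The *score* of $z$ at $t\in T$ is $\min(E_z,r)-d(z,t)$. Say that $z$ *captures* $t$ if its score exceeds every other score at $t$ by more than $10$. Its score is then nonnegative, since that of $t$ itself is, and so $d(z,t)\le r$. Put $v$ in $I$ if some $z$ captures $\tau(v)$ and
$$d(z,\tau(v))+d(\tau(v),v)\equiv\sigma_z\pmod2.$$

Suppose $u,v\in I$ are adjacent in $G_0$. Then $d(\tau(u),\tau(v))\le5$, so the same $z$ captures both. This gives an odd closed walk of length at most $2r+5\le g$ in $G_0$, which is impossible.

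The event $\{v\in I\}$ depends only on variables indexed within distance $r+12<g/4$ of $v$, which proves (2). It depends on $v$ only through $\tau(v)$ and the parity of $d(\tau(v),v)$, which proves (3).

For (1), first ignore the truncation at $r$. For every real $x$ we have $\Pr(E_z>x+10)\ge e^{-1/2}\Pr(E_z>x)$. Conditioning on the other variables, the probability that $z$ captures $t$ is at least $e^{-1/2}$ times the probability that $z$ has the highest score at $t$. Summing over $z$ and restoring the truncation, $t$ is captured with probability at least $e^{-1/2}-Ne^{-r/20}\ge1/2$. The parity condition then holds with probability $1/2$. ∎

## 4. Spots

Put $\kappa=\lceil10^{-8}\ell\rceil$. A *spot* is a $\kappa$-connected bipartite subgraph of $G_1$ with at most $2\ell$ vertices.

**Lemma 9.** Every subgraph of $G_1$ of average degree at least $\ell/100$ contains a spot.

*Proof.* Take a bipartite subgraph of minimum degree at least $\ell/400$. Apply Lemma 5 to it to get $(J_1,A_1,K_1)$, and then to $J_1$ to get $(J_2,A_2,K_2)$. Every edge of $J_2$ meets both $A_1$ and $A_2$.

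Take a path $a'abb'$ in $J_2$ and a short odd cycle $C$ through $ab$. The sets $K_1'=K_1\cup\{a',a\}$ and $K_2'=K_2\cup\{b,b'\}$ are disjoint. Each meets $C$ and induces a connected graph of diameter $O(h)$. The graph $J_2'=J_2-(V(C)\cup\{a',b'\})$ has minimum degree at least $\ell/15000$.

Apply Lemma 5 to $J_2'$ with a root $x\in A_1$, obtaining $(J_3,A_3,K_3,i_3)$. Apply it to $J_3$ with a root $y\in A_2$, obtaining $(J_4,A_4,K_4,i_4)$. Then $\delta(J_4)\ge10^{-6}\ell$.

Go from $x$ through $K_1'$, and from $y$ through $K_2'$, until first meeting $C$. Using the two arcs of $C$, we get $x$–$y$ paths of both parities and of length $O(g)$ that meet $J_2'$ only in $x,y$.

Suppose $J_4$ has a path of length $\ell$. Then it has a path $v_0\dots v_{\ell-1}$ with $v_0\in A_3$, and $v_j\in A_4$ for all $j$ of one parity. Through $K_3$ and $K_4$ we obtain $x$–$y$ paths in $J_2'$ of length $i_3+j+i_4$ for all these $j$. One of them forms a $C_\ell$ with one of the two paths above, a contradiction.

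So every path in $J_4$ has at most $\ell$ vertices. If $|J_4|>2\ell$, run depth-first search until exactly $\ell$ vertices are finished. All their neighbours are finished or on the stack, and the stack is a path. In either case, $J_4$ has a subgraph with at most $2\ell$ vertices and average degree at least $\delta(J_4)/2\ge4\kappa$. Apply Mader's theorem. ∎

For each spot $Q$, fix an edge $u_Qv_Q$ of $Q$ and a short odd cycle $C_Q$ through it.

**Lemma 10.** There are constants $D_0,M$ and an integer $s=\Omega(\ell)$, with $s\le\ell/1000$, such that the following hold for every spot $Q$.

**(a)** Let $u\ne v$ be vertices of $Q$ and let $|Z|\le s$. Then $Q$ has $u$–$v$ paths with interior avoiding $Z$ of every length in $[D_0,s]$ whose parity agrees with the bipartition of $Q$.

**(b)** There is no path in $G$ from $v_Q$ to another vertex of $Q$ that meets $C_Q$ only in $v_Q$, has at most $s/2$ vertices in $Q$, and has length in $[\ell-s,\ell-s/3]$.

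**(c)** No short cycle of $G$ contains an edge from each of $M$ vertex-disjoint spots.

*Proof.* (a) Deleting at most $\kappa/2$ vertices from $Q$ leaves a connected graph with minimum degree at least $\kappa/2$ and at most $2\ell$ vertices. Its diameter is therefore $O(1)$.

Choose $s=\Omega(\ell)$ with $200s(2\ell/\kappa)^2\le\kappa/2$. Apply Lemma 4 to $Q$, with $t=2s$ and $A=V(Q)\setminus(Z\cup\{u,v\})$, to get $x,y$. Join $u$ to $x$ and $v$ to $y$ by disjoint paths of length $O(1)$ with interiors avoiding $Z$. Then join $x$ to $y$ by a path of any even length in $[2,2s]$ whose interior avoids $Z$ and these two paths.

(b) Let $P$ be such a path, and let $P'$ be its extension along $C_Q-u_Qv_Q$ to $u_Q$. Their lengths have the same parity, but $u_Q$ and $v_Q$ lie on opposite sides of $Q$. By (a), one of $P,P'$ closes through $Q$ to a $C_\ell$.

(c) Let $M$ be an even constant with $M\ge4\ell/s$. Suppose $C$ is such a cycle, and mark one edge of $C$ from each of the $M$ spots.

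If $C$ is even, take a short odd cycle through a marked edge and cut it at its vertices on $C$. One of the resulting paths has a length whose parity disagrees with the bipartition of $C$. It forms an odd cycle with each of the two arcs of $C$ between its ends.

So in any case there is an odd cycle of length at most $2g$ with at least $M/2$ marked edges. By (a), we can replace $M/2$ of them by paths in their spots, of any odd lengths in $[D_0,s]$, with interiors avoiding the cycle. Some choice gives a $C_\ell$. ∎

## 5. A highly connected piece with small boundary

For $X\subseteq V(H)$, let $\partial X$ be the set of vertices of $H-X$ with an $H$-neighbour in $X$.

**Proposition 11.** There is a constant $\beta>0$ such that every $H\subseteq G_1$ with $\delta(H)\ge\ell/6$ has a nonempty vertex set $X$ satisfying:

* $|\partial X|\le\ell/1000$;
* $H[X]-Z$ is connected and has diameter $O(1)$ whenever $|Z|\le\beta\ell$.

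*Proof.* Put $\eta=1/3000$. Take a maximal family $Q_1,\dots,Q_a$ of vertex-disjoint spots in $H$, and let $Y$ be the union of their vertex sets. By Lemma 9, $a\ge1$ and every subgraph of $H-Y$ has average degree less than $\ell/100$.

Let $Y_0=Y$, and obtain $Y_{j+1}$ from $Y_j$ by adding all vertices with at least $\ell/12$ neighbours in $Y_j$. Put $U_j=V(H)\setminus Y_j$. Each vertex of $U_{j+1}$ has more than $\ell/12$ neighbours in $U_j$, so
$$|U_{j+1}|\le|U_j|/8.\tag{1}$$
The *level* of $v$ is the least $j$ with $v\in Y_j$. It is finite by (1).

**Step 1: $|U_{B+1}|\le2|Y|$ for a sufficiently large constant $B$.**

Order $U_0$ so that every vertex has fewer than $\ell/100$ later neighbours. A vertex of level $j\ge2$ has more than $\ell/12-\ell/100>\ell/50$ earlier neighbours of level at least $j-1$. By Hall's theorem, we can give each such vertex two of these neighbours as children, using no child twice.

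This defines a rooted forest on $U_0$ whose leaves are exactly the vertices of level $1$. The height of a vertex (its greatest distance to a leaf below it) is at least its level minus one. Let $b$ be the number of vertices of height exactly $B$. These are the leaves of the subforest of vertices of height at least $B$. Every vertex of $U_{B+1}$ has two children in this subforest, so $|U_{B+1}|\le b$.

The subtrees rooted at height $B$ are disjoint. In each, choose a leaf-to-leaf path of length between $B$ and $2B$, and call it a *handle*. Each end of a handle has at least $\ell/12$ neighbours in $Y$.

Suppose $b>2|Y|$. We sort handle ends into groups. While at least $|Y|$ ends are ungrouped, the bipartite graph between them and $Y$ has average degree at least $\ell/12$, so it contains a spot. The ends in this spot, of which there are at least $\kappa$, form a new group. We finish with $q\le2b/\kappa$ groups, and at least $b/2$ handles have both ends grouped.

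Regard these handles as the edges of a multigraph on the groups. Any set of more than $2q$ edges contains a subgraph of minimum degree at least $3$, and hence a cycle of length $O(h)$; loops and $2$-cycles are allowed. So there are edge-disjoint cycles of length $O(h)$ covering at least $b/2-2q\ge b/4$ edges. Some group lies on at least $b/(4q)\ge\kappa/8$ of them. Let $Q$ be its spot.

Discard the at most $g$ cycles that use a handle meeting $C_Q$. At least $\ell/B$ cycles through this group remain. Concatenate some of them into a closed trail with between $\ell/B$ and $\ell/B+O(h)$ handles.

Starting from $v_Q$, traverse these handles in order. Join $v_Q$ to the first handle, and each handle to the next, by a path of length at most $D_0+1$ in the spot of the relevant group. Choose the interiors of these joins to avoid $C_Q$, the chosen handles and the earlier joins. Lemma 10(a) allows this. Indeed, these spots contain no inner vertex of a handle, so for large $B$ the number of vertices to avoid is at most
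$$g+(D_0+2)(\ell/B+O(h))\le s/2.$$

The resulting path has length at least $\ell$, has at most $s/2$ vertices in $Q$, and returns to $Q$ at least once in every $O(h)$ steps. An initial segment of it contradicts Lemma 10(b). This completes Step 1.

By (1) and $|Y|\le2a\ell$, there is a constant $D$ with $|U_D|\le\eta\ell a/(3M)$. Call the vertices of $U_D$ *deep*.

**Step 2: a set with small boundary.**

A *link* is a path in $H$ of length at most $4D+2$ with its ends in two different spots $Q_i$. Take a maximal family of vertex-disjoint links in which each pair of spots is joined at most twice. Let $W$ be its vertex set, and let $\Gamma$ be the corresponding multigraph on the spots.

By Lemma 10(a), a closed trail of length $O(h)$ in $\Gamma$ gives a short cycle of $H$ containing an edge of every spot visited: join consecutive link ends inside their spot. By Lemma 10(c), such a trail visits fewer than $M$ spots. This has two consequences.

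* By Corollary 6, $\Gamma$ has $O(a)$ edges, so $|W|=O(a)$.
* Each component of the graph of double edges of $\Gamma$ has fewer than $M$ spots. Otherwise we could walk around a doubled tree on $M$ spots.

A *cluster* is the union of the vertex sets of the spots in one such component (possibly a single spot). There are at least $a/M$ clusters. The *territory* of a cluster $Y^*$ is the set of vertices within distance $2D+1$ of $Y^*\setminus W$ in $H-W$. Different territories are disjoint, by maximality of the family of links.

For each cluster, take a maximal family of vertex-disjoint paths of length at most $2D+1$ that start in the cluster and meet $W$ exactly in their last vertex. Length zero is allowed. Apart from their last vertices, these paths lie in the territory of the cluster.

Form a bipartite graph between the spots $Q_i$ and $W$, with one edge for each chosen path. It is simple. Two paths from the same spot are disjoint, and any two chosen paths can share only their last vertex. So a cycle of length between $2M$ and $O(h)$ in this graph would again give a short cycle of $H$ contradicting Lemma 10(c). By Corollary 6, there are $O(a+|W|)=O(a)$ chosen paths.

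By averaging, some cluster $Y^*$ has $O(1)$ chosen paths and at most $\eta\ell$ deep vertices in its territory. Let $S_0$ be the vertex set of its chosen paths, so $|S_0|=O(1)$. By maximality, the ball of radius $2D+1$ about $Y^*\setminus S_0$ in $H-S_0$ avoids $W$. It therefore lies in the territory of $Y^*$ and contains no vertex of $Y\setminus Y^*$.

Let $X_0$ be the set of non-deep vertices within distance $D$ of $Y^*\setminus S_0$ in $H-S_0$. It is nonempty. Suppose $v\notin S_0$ is not deep and has a neighbour in $X_0$. Descending through the levels gives a path of length at most $D$ from $v$ to $Y$ avoiding $S_0$. This path stays in the ball above, so it ends in $Y^*$, and hence $v\in X_0$. Thus
$$|\partial X_0|\le|S_0|+\eta\ell\le2\eta\ell,\qquad |X_0\cap Y|\le2M\ell.$$

**Step 3: connectivity.**

Let $|Z|\le\eta\ell$. Every $v\in X_0\setminus Z$ has at least $\ell/12-3\eta\ell\ge\ell/13$ neighbours in $X_0\setminus Z$, and these can be taken of lower level if $v\notin Y$. If they do not all lie in $Y$, move to one outside $Y$ and repeat. This stops after at most $D$ moves.

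So every ball of radius $D+1$ in $H[X_0]-Z$ contains at least $\ell/13$ vertices of $X_0\cap Y$. At most $26M$ such balls can be pairwise disjoint. Hence $H[X_0]-Z$ has at most $26M$ components, each of diameter $O(1)$.

Put $\beta=\eta/(26M)$. Starting from $H[X_0]$, whenever a component can be disconnected by deleting at most $\beta\ell$ vertices, delete them. By the bound on the number of components, this stops after fewer than $26M$ steps. Let $X$ be the vertex set of a final component. Then $|\partial X|\le3\eta\ell$. Deleting at most $\beta\ell$ further vertices leaves $H[X]$ connected, with diameter $O(1)$ by the previous paragraph. ∎

**Lemma 12.** Let $H$ and $X$ be as in Proposition 11.

**(a)** Every subgraph $F$ of $H[X]$ with $\delta(F)\ge0.9\ell$ has at most $m$ vertices.

**(b)** If $H[X]$ is not bipartite, distinct vertices of $X$ are at distance more than $g/2$ in $G_0$.

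*Proof.* (a) Bondy's theorem excludes $\ell\le|F|<1.8\ell$. Suppose $|F|\ge1.8\ell$. In $H[X]$, any two non-adjacent vertices are joined by $\Omega(\ell)$ internally disjoint paths of length $O(1)$.

Put each vertex of $X$ in a set $R$ independently with probability $1/10$. By Chernoff's inequality and a union bound over $O(N^2)$ events, we can fix $R$ so that:

* every vertex of $X$ has at least $\ell/100$ neighbours in $R$;
* $F-R$ has at least $1.5\ell$ vertices and minimum degree at least $0.8\ell$;
* each non-adjacent pair has $\Omega(\ell)$ of its paths with interior in $R$.

By Lemma 9, $H[R]$ contains a spot $Q$. The graph $F-R-V(C_Q)$ has at least $1.4\ell$ vertices and minimum degree at least $0.7\ell$. It has two disjoint paths of length at least $0.6\ell$: use Dirac's bound if it is connected, and two components otherwise. Shorten them to paths $P_1,P_2$ of total length $\ell-\lceil s/2\rceil$.

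Choose $z\in V(Q)\setminus V(C_Q)$. Join $v_Q,P_1,P_2,z$ into one path, using three paths of length $O(1)$ with interiors in $R\setminus V(C_Q)$. This contradicts Lemma 10(b).

(b) Otherwise take a shortest $G_0$-path $P$ between two distinct vertices of $X$, say $u$ and $v$. It has length at most $g/2$ and its interior avoids $X$. Since $H[X]$ has diameter $O(1)$, it has an odd cycle of length $O(1)$. By Proposition 11, $u$ and $v$ can be joined to this cycle by disjoint paths of length $O(1)$ in $H[X]$. So $H[X]$ has $u$–$v$ paths of both parities and of length $O(1)$. One of them forms a short odd cycle with $P$, contrary to the definition of $G_0$. ∎

## 6. Proof of Theorem 1

Start with $H=G_1$. If $H$ has a vertex of degree less than $\ell/6$, delete it. Otherwise delete a set $X$ given by Proposition 11. Repeat until nothing remains.

Having fixed this decomposition, take independent copies $I_1,\dots,I_m$ of the random set in Lemma 8, and put $L(v)=\{i:v\in I_i\}$. Vertices adjacent in $G_0$ have disjoint lists. By Lemma 8(1), Lemma 8(3) and Chernoff's inequality, with probability $1-o(1)$ every list has at least $\ell/10$ colours in each half of $\{1,\dots,m\}$. It therefore suffices to colour $G_1$ properly from the lists.

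We colour in reverse order of deletion. A vertex deleted on its own has an available colour. When we reach a set $X$, its coloured $G_1$-neighbours form the set $S=\partial X$ from the time of its deletion, and $|S|\le\ell/1000$. If $H[X]$ is bipartite, use one half of the palette on each side, avoiding the colours on $S$.

Suppose $H[X]$ is not bipartite. By Lemmas 8 and 12(b), the events $\{i\in L(v)\}$ with $v\in X$ and $1\le i\le m$ are mutually independent, each of probability at least $1/4$. We show that, with high probability, every colouring of $S$ extends to $X$.

Repeatedly delete vertices of degree less than $0.9\ell$ from $H[X]$, and let $F$ be the remaining vertex set, possibly empty. By Lemma 12(a), $|F|\le m$. Order $X\setminus F$ so that each vertex has fewer than $0.9\ell$ neighbours among $F$ and its predecessors.

Take a maximal family of vertex-disjoint paths $xwy$ in $H$ with $x,y\in F$ and $w\in S$. Let $S_1$ be the set of their middle vertices. Then
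$$|F|+|S_1|\le m.\tag{2}$$
Otherwise, choose $\ell-|F|$ of these paths and add their pairs $xy$ as edges to $H[F]$. Pósa's theorem gives a Hamilton cycle through these edges. Replacing them by the paths gives a $C_\ell$.

Let $F_0$ consist of the vertices of $F$ that lie on a path of the family or have a neighbour in $S\setminus S_1$. By maximality, each vertex of $S\setminus S_1$ has at most one neighbour in $F$ off these paths. Hence $|F_0|\le2|S|$. Put $F_1=F\setminus F_0$ and $f=|F_1|$. All neighbours of $F_1$ in $S$ lie in $S_1$.

Given a colouring of $S$, let $\Phi$ and $\Phi_1$ be the sets of colours on $S$ and $S_1$. Proceed as follows, breaking ties by a fixed rule.

1. Greedily give the vertices of $F_0$ distinct colours from their lists, avoiding $\Phi$.
2. Take the first $f$ colours that are neither in $\Phi_1$ nor used on $F_0$. They exist by (2). Assign them bijectively to $F_1$, respecting the lists.
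3. Greedily colour $X\setminus F$ from the lists, avoiding $\Phi$ and the colours of neighbours already coloured.

If this succeeds, it gives a proper extension. The procedure depends on the colouring of $S$ only through $(\Phi,\Phi_1)$. There are at most $(1000e)^{2\ell/1000}\le e^{\ell/60}$ such pairs.

Fix one pair, and reveal each list only when it is needed. In steps 1 and 3, each vertex has at least $0.09\ell$ permitted colours, determined before its list is revealed. It fails with probability at most $(3/4)^{0.09\ell}\le e^{-\ell/40}$.

In step 2, either $F$ is empty or $f\ge0.8\ell$. By Hall's theorem, failure gives, for some $i$, a set of $i$ vertices whose lists all miss some $f-i+1$ of the $f$ colours. This has probability at most
$$\sum_{i=1}^f\binom fi\binom f{i-1}(3/4)^{i(f-i+1)}\le2\sum_{i\ge1}\bigl(f^2(3/4)^{f/2}\bigr)^i\le e^{-\ell/40}.$$

The sets $X$ are disjoint and have total size at most $N$. So the probability of any failure, over all sets $X$ and all pairs $(\Phi,\Phi_1)$, is at most $2Ne^{\ell/60-\ell/40}=o(1)$. Some choice of lists therefore yields an $m$-colouring of $G$. ∎

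## 7. The lower bound in Theorem 2

We follow the strategy of [20], with a random graph in place of their Mycielski graph. We use two known results.

* (Erdős, Faudree, Rousseau and Schelp [6]; see also [20].) In a $C_\ell$-free graph, every ball of radius $(\ell-1)/2$ has chromatic number at most $2\ell$.
* (Bourneuf, Steiner, Thomassé and Wigderson [4, §2.3].) Let $P$ be a non-bipartite graph, $b\ge1$ and $\varepsilon>0$. There is a graph $P'$ with $\delta(P')\ge(\frac1{3|P|}-\varepsilon)|P'|$, whose odd girth exceeds that of $P$ by at least $4$, and such that $P'\to J$ implies $P\to J$ whenever $|J|\le b$.

Let $F$ have odd girth at least $\ell$ and $\chi(F)>2\ell$. Form $P$ by joining a new vertex to all vertices of $F$ by internally disjoint paths of length $(\ell-1)/2$. Then $P$ has odd girth at least $\ell$ and $|P|\le\ell|F|$. By the first result, $P$ is not homomorphic to any $C_\ell$-free graph. By the second,
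$$\delta_{\hom}(C_\ell)\ge\frac1{3\ell|F|}.$$

To construct $F$, put $\Delta=\lceil100\ell\log\ell\rceil$ and $\nu=10\Delta^\ell$, and consider the random graph $G(\nu,\Delta/\nu)$. The expected number of cycles shorter than $\ell$ is at most $\Delta^\ell$. With $t=\lceil\nu/(4\ell)\rceil$, the expected number of independent $t$-sets is at most $(4e\ell)^t\exp(-\frac\Delta\nu\binom t2)=o(1)$. So in some outcome, deleting at most $\nu/2$ vertices leaves a graph $F$ of girth at least $\ell$ with $\chi(F)>2\ell$. Since $\nu=\ell^{(1+o(1))\ell}$, Theorem 2 follows. ∎

## 8. Proof of Theorem 3

For the lower bound we use Schrijver graphs, as in [8]. With $p=q(\ell+1)/2$, the graph $\mathrm{SG}(2p+q,p)$ is vertex-critical with chromatic number $q+2$ [18]. It has odd girth at least $2p/q+1>\ell$, and it has $\frac{2p+q}{p+q}\binom{p+q}q=O_q(\ell^q)$ vertices. Hence $\delta_\chi(\mathcal C_\ell,q+1)=\Omega_q(\ell^{-q})$.

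For the upper bound, put $\lambda=\lfloor(\ell-7)/(14q)\rfloor$ and $R=q\lambda$, with $\ell$ large. Let $G$ be $\mathcal C_\ell$-free with $\delta(G)>|G|/\lambda^q$. We show that $\chi(G)\le q+1$. The argument uses minimal separators as in [15], and is in the spirit of [10].

Take a maximal set $T$ of vertices with pairwise disjoint neighbourhoods. Then $|T|<\lambda^q$, and every vertex is within distance $2$ of $T$. Let $A$ be the graph on $T$ joining the pairs at distance at most $7$ in $G$. Write $B(x,j)$ for the ball of radius $j$ about $x$ in $A$.

Put $T_0=T$. For $i=1,\dots,q$, let $T_i$ be a smallest subset of $T_{i-1}$ such that each component of $A[T_{i-1}\setminus T_i]$ lies in some ball $B(x,R)$. For $x\in T$ and $0\le j\le R$,
$$|T_i\cap B(x,j)|\le|T_{i-1}\cap(B(x,j+1)\setminus B(x,j))|,$$
because removing the left-hand set from $T_i$ and adding the right-hand set preserves the required property. Summing over $\lambda$ consecutive values of $j$ gives
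$$|T_{i-1}\cap B(x,(q-i+1)\lambda)|\ge\lambda\,|T_i\cap B(x,(q-i)\lambda)|.$$
A vertex $x\in T_q$ would now give $|T|\ge\lambda^q$. So $T_q=\varnothing$.

Let $V_i$ be the set of vertices within distance $3$ of $T_{i-1}\setminus T_i$ in $G$. Every edge of $G$ lies inside some $V_i$. Each component of $G[V_i]$ lies in a ball of $G$ of radius $7R+3$. This ball is bipartite, since $2(7R+3)+1\le\ell$.

Choose one side of a bipartition of each $G[V_i]$. These $q$ independent sets together meet every edge, so the remaining vertices are also independent. Hence $\chi(G)\le q+1$. ∎
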